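\documentclass[11pt]{article}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[a4paper,margin=2.8cm]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\newcommand{\MGL}{\mathrm{MGL}}
\newcommand{\BP}{\mathbb{BP}}
\newcommand{\SH}{\mathcal{SH}}
\newcommand{\NAlg}{\mathrm{NAlg}}
\newcommand{\NSym}{\mathrm{NSym}}
\newcommand{\Map}{\mathrm{Map}}
\newcommand{\map}{\mathrm{map}}
\newcommand{\Or}{\mathrm{Or}}
\newcommand{\FG}{\mathcal{FG}}
\newcommand{\RR}{\mathcal{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\F}{\mathbb{F}}
\newcommand{\one}{\mathbf{1}}

\begin{document}

\title{\bf Commutative Brown--Peterson spectra\\ and formal groups in characteristic $p$}
\author{Claude}
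\date{Autonomous unpublished manuscript}
\maketitle

\begin{abstract}
We prove that the even $p$-local normed motivic spectra over a finite field of characteristic $p$ form an ordinary category, equivalent to that of graded formal group laws over $\Z_{(p)}$-algebras and strict isomorphisms. Thus every formal group has a unique and functorial coherently commutative realization, with no flatness hypothesis. We also determine the noetherian bases of finite dimension over which the motivic Brown--Peterson spectrum at $p$ is an $E_\infty$-ring: they are exactly those on which $p$ is nilpotent.
\end{abstract}

\section{Introduction}

In \cite{Ve}, Vezzosi identified the ring maps out of the algebraic cobordism spectrum $\MGL$ with orientations and with isomorphisms of formal group laws. From this he obtained a motivic Quillen idempotent and the Brown--Peterson spectrum $\BP$. All of this takes place up to homotopy. The question addressed here is how much of the correspondence between ring spectra and formal groups holds with coherent commutativity, and in particular whether $\BP$ is an $E_\infty$-ring.

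We answer the second question over every noetherian base $S$ of finite dimension. The spectrum $\BP$ has an $E_\infty$-structure if and only if $p$ is nilpotent on $S$, and the same holds for the Morava $K$-theories (Theorem \ref{may}). In that case $\BP$ has the stronger structure of a normed spectrum in the sense of Bachmann and Hoyois \cite{BHy}. This structure is unique, and Quillen's splitting respects it (Theorem \ref{bp}).

Over an algebraic extension of $\F_p$ we also answer the first question. There, passing to the formal group is an \emph{equivalence} between even $p$-local normed spectra and graded formal group laws (Theorem \ref{main}). This is a Goerss--Hopkins--Miller theorem for all formal groups at once. It follows that every $p$-local free cohomology theory is represented by a normed spectrum. For odd $p$, it also follows that all Smith--Toda complexes exist and are normed.

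The closest earlier work is the following. Naumann, Spitzweck and \O stv\ae r \cite{NSO} realize Landweber exact formal groups, without coherent multiplications. Away from the characteristic, the cellular stable category becomes algebraic after killing $\tau$ or truncating in the Chow $t$-structure (\cite{GWX}, \cite{BKWX}). The idea that free normed algebras in characteristic $p$ behave like polynomial algebras is Bachmann's \cite{Ba2}. Bachmann and Hopkins \cite{BHp} develop it to prove the Hopkins--Morel isomorphism at the characteristic, and they observe that $\MGL_{(p)}$ is then a free normed algebra on a pointed spectrum. Propositions \ref{poly} and \ref{orient} are versions of these two observations over a general base, proved here for completeness. To my knowledge Theorems \ref{main}, \ref{bp} and \ref{may} are new. Their proofs are short, because the hard inputs are quoted: the theorem of \cite{BHp} for the classification, and those of Lawson and Senger for non-existence.

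The paper is arranged as follows. Section 2 recalls the topological problem. Section 3 computes free normed algebras and quotients. Section 4 proves the classification. Section 5 treats the Quillen idempotent and $\BP$, and does not use the theorem of \cite{BHp}.

\section{A motivation}

A complex oriented ring spectrum has a formal group, and one would like to reverse this construction. Landweber's theorem does so up to homotopy, for formal groups that are flat over their moduli stack. To glue the resulting spectra, or to take fixed points of group actions, one needs $E_\infty$-rings that depend coherently on the formal group. Goerss, Hopkins and Miller \cite{GH} achieved this for Lubin--Tate deformations, and Lurie \cite{Lu2} for suitable families of $p$-divisible groups.

In topology there is no such theorem for all formal groups. An $E_2$-ring in which $p=0$ is an $H\F_p$-module, by the theorem of Hopkins and Mahowald (\cite{MNN}, Theorem 4.18). Even the universal $p$-typical law, which is Landweber exact, fails. Its spectrum $BP$ is an $E_4$-ring \cite{BM}, but May's question whether it is $E_\infty$ has a negative answer.

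\begin{theorem}[Lawson \cite{La} for $p=2$, Senger \cite{Se} for $p$ odd]\label{LS}
Neither the topological spectrum $BP$ nor its $p$-completion admits an $E_{2p^2+4}$-ring structure.
\end{theorem}

These obstructions are power operations, which come from the cohomology of the symmetric groups. For a normed motivic spectrum the corresponding role is played by the \emph{\'etale} classifying spaces of these groups. Morel and Voevodsky (\cite{MV}, \S4.3) noticed that the \'etale classifying space of $\Z/p$ is $\mathbb A^1$-contractible in characteristic $p$. One may therefore expect that, $p$-locally in characteristic $p$, no obstruction is left. We show that this is so.

\section{Normed spectra and extended powers}

Fix a prime $p$. Base schemes $S$ are noetherian of finite Krull dimension. We say that $S$ has \emph{characteristic $p$} if $p$ is nilpotent on $S$. We work in the stable motivic $\infty$-category $\SH(S)$, with unit $\one$, mapping spaces $\Map$ and mapping spectra $\map$. Put
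\[
\pi_{a,b}E=[S^{a,b},E],\qquad E_q=\pi_{2q,q}E,\qquad E_*=\textstyle\bigoplus_{q\in\Z}E_q .
\]
A spectrum is \emph{cellular} if it lies in the localizing subcategory generated by the spheres. A map of cellular spectra is an equivalence if it is an isomorphism on $\pi_{**}$. We write $M=\MGL_{(p)}$, and $L$ for the graded Lazard ring tensored with $\Z_{(p)}$.

Let $T=\Sigma^{-2,-1}\Sigma^\infty\mathbb P^\infty$. An \emph{orientation} of a homotopy commutative ring spectrum $E$ is an extension of its unit along the bottom cell $\one\to T$. We use the following facts (\cite{Ve}; \cite{NSO}, \S6 for a general base). Orientations correspond to homotopy classes of ring maps $\MGL\to E$. An orientation $x$ gives a graded formal group law $F_x$ over the commutative ring $E_*$. The other orientations are the series $g(x)=x+\sum_{i\ge1}g_ix^{i+1}$ with $g_i\in E_i$, and $g$ is a strict isomorphism $F_x\to F_{g(x)}$. The module $M\wedge T$ is free on classes $b_0=1,b_1,b_2,\dots$, with $b_i$ of bidegree $(2i,i)$, and $M\wedge\MGL$ is free on the monomials in $b_1,b_2,\dots$.

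For every field $K$ one has $\MGL^{0,0}(K)=\Z$ (\cite{Ho}, \S3), and the pullbacks to the points of a base scheme $X$ are jointly conservative (\cite{BHy}, B.3). Hence:
\begin{quote}
$(*)$ If the values of $c\in\MGL^{0,0}(X)$ at all points are units in a subring $\Lambda\subset\mathbb Q$, then $c$ acts invertibly on $\MGL_X\otimes\Lambda$.
\end{quote}

A \emph{normed spectrum} is a spectrum $E$ with coherent multiplications $f_\otimes E_Y\to E_X$, one for each finite \'etale map $f:Y\to X$ of smooth $S$-schemes (\cite{BHy}, 7.1). Taking split covers gives an underlying $E_\infty$-ring. Normed spectra form an $\infty$-category $\NAlg(S)$, about which we need three results of \cite{BHy}.
\begin{itemize}
\item[(N1)] (7.6.) $\NAlg(S)$ is presentable. The forgetful functor to $E_\infty$-rings is conservative and preserves limits and colimits. So pushouts are relative smash products, and limits and sifted colimits are computed in $\SH(S)$.
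\item[(N2)] (16.26.) The free normed spectrum on $E$ is $\NSym(E)=\bigoplus_{n\ge0}D_n(E)$, where
\[
D_n(E)=\mathop{\rm colim}_{f:Y\to X}\ (X\to S)_\sharp\, f_\otimes E_Y .
\]
The colimit runs over the finite \'etale covers of degree $n$ of smooth $S$-schemes. The split cover of $S$ gives the $n$-fold product $E^{\wedge n}\to D_n(E)$.
\item[(N3)] (16.19, 16.28, 16.30.) $\MGL$ is normed. If $\xi$ is a virtual bundle of rank $r$ on a presheaf $B$, there is a Thom equivalence $\MGL\wedge B^\xi\simeq\Sigma^{2r,r}\MGL\wedge B_+$, natural in $(B,\xi)$.
\end{itemize}
The norm of an integer $m$ along a cover of degree $n$ has value $m^n$ at every point. By $(*)$ and \cite{BHy}, 12.6, the localizations $\MGL[1/m]$ are therefore normed, and so is $M$.

For a finite group $G$, let $BG$ be the presheaf of groupoids of \'etale $G$-torsors.

\begin{lemma}\label{sym}
If $S$ has characteristic $p$, the base point induces an equivalence $M\to M\wedge(B\Sigma_n)_+$.
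\end{lemma}

\begin{proof}
Let $U_m$ be the scheme of ordered $n$-tuples of distinct points of $\mathbb A^m$. For $G\subset\Sigma_n$ one has $BG\simeq\mathop{\rm colim}_mU_m/G$ (\cite{MV}, \S4.2), so $BG$ is compatible with base change. Since $\SH(S)\simeq\SH(S_{\rm red})$, we may take $S=\mathop{\rm Spec}\F_p$.

We first show that $BH$ is motivically contractible for every $p$-group $H$. It is enough to consider presheaves on affine schemes. On these, $\mathbb G_a$ has no higher \'etale cohomology. By the Artin--Schreier sequence, $B(\Z/p)$ is then the presheaf quotient of $\mathbb G_a$ by an action of $\mathbb G_a$, and $H^2_{\text{\'et}}(-,\Z/p)=0$. If $Z\subset H$ is central of order $p$, the vanishing of $H^2$ shows that $B(H/Z)$ is the presheaf quotient of $BH$ by the action of $BZ$. Motivic localization preserves colimits and finite products. So $BZ$ is contractible and $BH\simeq B(H/Z)$, and we conclude by induction on $|H|$.

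Now let $H$ be a Sylow $p$-subgroup of $\Sigma_n$. The map $g:U_m/H\to X=U_m/\Sigma_n$ is finite \'etale of degree $r$ prime to $p$. The composite
\[
\one_X\to g_*\one\simeq g_\sharp\one\to\one_X
\]
is compatible with base change and equals $r$ when $g$ is split. Its image in $\MGL^{0,0}(X)$ therefore has value $r$ at every point. By $(*)$, the map $M\wedge(U_m/H)_+\to M\wedge(U_m/\Sigma_n)_+$ has a section. In the colimit,
\[
[C,M]=[C,M\wedge BH_+]\to[C,M\wedge(B\Sigma_n)_+]
\]
is onto for every compact $C$. It is also injective, since the base point is a retract of $B\Sigma_n$.
\end{proof}

For a normed spectrum $A$ and $q\in\Z$, let $A\{x\}=A\wedge\NSym(S^{2q,q})$. This is the free normed $A$-algebra on a class $x$ of \emph{degree $q$}. We use the same notation for several variables.

\begin{proposition}\label{poly}
Let $S$ have characteristic $p$ and let $A$ be a normed $M$-algebra. Then $A\{x_j:j\in J\}$ is the free $A$-module on the monomials in the $x_j$.
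\end{proposition}

\begin{proof}
By (N1) we may take $A=M$ and a single variable, of degree $q$. For $f:Y\to X$ finite \'etale, $f_\otimes S^{2q,q}$ is the Thom spectrum of the virtual bundle $q\cdot f_*\mathcal O_Y$ (\cite{BHy}, \S4). So $D_n(S^{2q,q})$ is the Thom spectrum of a virtual bundle of rank $nq$ on $B\Sigma_n$. By (N2) and (N3), the map
\[
x^n:\Sigma^{2nq,nq}M\to M\wedge D_n(S^{2q,q})
\]
is equivalent to a suspension of the map in Lemma \ref{sym}.
\end{proof}

\begin{corollary}\label{quot}
In the same situation, let $c,c_1,c_2,\dots$ be homogeneous elements of $A_*$.

{\rm(i)} The $A$-module $A/(c_1,c_2,\dots)$, the smash product over $A$ of the cofibers $A/c_j$, underlies a normed $A$-algebra. It admits a normed $A$-algebra map to every normed $A$-algebra in which all the $c_j$ vanish.

{\rm(ii)} The $A$-module $A[c^{-1}]$ underlies a normed $A$-algebra.
\end{corollary}

\begin{proof}
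Form the pushout $A\wedge_{A\{x\}}A$ along $x\mapsto c_j$ and $x\mapsto0$. By Proposition \ref{poly}, the second copy of $A$ is the cofiber of $x$ as an $A\{x\}$-module. So the pushout is $A/c_j$ as an $A$-module. A nullhomotopy of $c_j$ in a normed $A$-algebra gives a map out of this pushout. Taking the coproduct over $j$ proves (i).

For (ii), take $y$ of degree $-\deg c$. By Proposition \ref{poly}, the module underlying $A\{y\}/(1-cy)$ is the mapping telescope of $c$.
\end{proof}

\section{Orientations, normed maps and formal group laws}

Let $\Or(E)$ be the space of orientations of $E$, that is, the fiber of $\Map(T,E)\to\Map(\one,E)$ over the unit.

\begin{proposition}\label{orient}
If $S$ has characteristic $p$ and $E$ is a $p$-local normed spectrum, then
\[
\Map_{\NAlg(S)}(M,E)\to\Or(E)
\]
is an equivalence. In particular every homotopy ring map $M\to E$ lifts to a normed map.
\end{proposition}

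\begin{proof}
We may assume that $E$ has an orientation, since otherwise both spaces are empty. The functor $\Or$ is corepresented by $N=\NSym(T)\wedge_{\NSym(\one)}\one$, and the canonical orientation gives a normed map $N\to M$.

The normed $M$-algebra $M\wedge N$ corepresents the $M$-linear maps out of $M\wedge T$ that extend the unit. So it is $M\{b_1,b_2,\dots\}$. By Proposition \ref{poly}, the map $M\wedge N\to M\wedge M$ sends a basis to a basis, and is an equivalence.

As $E$ is $p$-local and oriented, it is a retract of $E\wedge M$. Hence $E\wedge N\to E\wedge M$ is an equivalence of normed $E$-algebras. Taking normed $E$-algebra maps to $E$ gives the result.
\end{proof}

In the rest of this section, $k$ is an algebraic extension of $\F_p$ and $S=\mathop{\rm Spec}k$. We quote one theorem.

\begin{theorem}[Bachmann--Hopkins, \cite{BHp}, Theorem 7.2]\label{HM}
The quotient of $\MGL$ by polynomial generators of the Lazard ring is the motivic Eilenberg--Mac Lane spectrum $H\Z$, with no prime inverted.
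\end{theorem}

As in \cite{Ho}, \S8, this gives a convergent spectral sequence $H^{**}(X,\Z_{(p)})\otimes L\Rightarrow M^{**}(X)$ for smooth $X$. Motivic cohomology $H^{a,b}(X)$ vanishes for $a>2b$. Moreover $H^{a,b}(k,\Z_{(p)})=0$ unless $a=b=0$; this holds rationally by \cite{Q} and modulo $p$ by \cite{GL}. Therefore
\begin{equation}\label{coeff}
M^{a,b}(X)=0\ \ (a>2b),\qquad M_*=L,\qquad \pi_{a,b}M=0\ \ (a\ne2b).
\end{equation}

Let $\mathcal P$ be the category of polynomial $L$-algebras on finitely many homogeneous variables, of arbitrary degrees in $\Z$, with graded $L$-algebra maps. An \emph{animated graded $L$-algebra} is a presheaf of spaces on $\mathcal P$ that takes finite coproducts to products. These form the free completion of $\mathcal P$ under sifted colimits (\cite{Lu1}, 5.5.8). Its discrete objects are the ordinary graded $L$-algebras. Write $R_q$ for the value of $R$ on $L[x]$, where $\deg x=q$.

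\begin{proposition}\label{anim}
There is a fully faithful, colimit-preserving functor $\RR$ from animated graded $L$-algebras to normed $M$-algebras, with
\[
\pi_{2q+i,q}\RR(R)=\pi_iR_q\qquad(i\ge0).
\]
Its essential image consists of the cellular algebras $E$ such that $\pi_{a,b}E=0$ for $a<2b$.
\end{proposition}

\begin{proof}
Let $P=M\{x_1,\dots,x_r\}$. By Proposition \ref{poly} and (\ref{coeff}), $P_*=L[x_1,\dots,x_r]$ and $\pi_{a,b}P=0$ for $a\ne2b$. If $y_j$ has degree $q_j$, the space of normed $M$-algebra maps $M\{y_1,\dots,y_s\}\to P$ is $\prod_j\Map(S^{2q_j,q_j},P)$. It is thus discrete, and equal to the set of graded $L$-algebra maps $L[y_1,\dots,y_s]\to P_*$. So $P\mapsto P_*$ identifies the full subcategory of these free algebras with $\mathcal P$.

The resulting functor from $\mathcal P$ to normed $M$-algebras preserves finite coproducts. It therefore extends to a colimit-preserving functor $\RR$ on animated algebras (\cite{Lu1}, 5.5.8.15). Its right adjoint $\Gamma$ is given by $\Gamma(E)_q=\Map(S^{2q,q},E)$.

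By (N1), the functor $R\mapsto\map(S^{2q,q},\RR(R))$ preserves sifted colimits. Its values on $\mathcal P$ are connective spectra, so all its values are connective. On connective spectra $\Omega^\infty$ preserves sifted colimits. Hence the unit $R\to\Gamma\RR(R)$ is a transformation between functors that preserve sifted colimits. It is an equivalence on $\mathcal P$, hence everywhere. This proves full faithfulness and the formula for homotopy groups. It also shows that $\pi_{a,b}\RR(R)=0$ for $a<2b$. The spectrum $\RR(R)$ is cellular, being a sifted colimit of cellular spectra.

Conversely, let $E$ be as in the statement. The counit $\RR\Gamma(E)\to E$ becomes an equivalence under $\Gamma$, so it is an isomorphism on $\pi_{a,b}$ for $a\ge2b$. For $a<2b$ both groups vanish. Both spectra are cellular, so the counit is an equivalence.
\end{proof}

\begin{definition}
A normed spectrum $E$ over $k$ is \emph{even} if it is $p$-local and cellular, and $\pi_{a,b}E=0$ for $a\ne2b$.

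The category $\FG$ has as objects the pairs $(R,F)$, where $R$ is a commutative $\Z$-graded $\Z_{(p)}$-algebra and $F=\sum a_{ij}x^iy^j$ is a formal group law with $a_{ij}\in R_{i+j-1}$. A morphism $(R,F)\to(R',F')$ is a graded ring map $\varphi:R\to R'$ together with a graded strict isomorphism $g:F'\to\varphi_*F$.
\end{definition}

\begin{theorem}\label{main}
Every even normed spectrum over $k$ is orientable. Choose an orientation $x$ on each. Then
\[
E\longmapsto(E_*,F_x)
\]
is an equivalence from the full subcategory of even objects of $\NAlg(k)$ to the ordinary category $\FG$.
\end{theorem}

\begin{proof}
Let $E$ be even. The spectrum $T$ is built from $\one$ by attaching one cell of bidegree $(2i,i)$ for each $i\ge1$. The obstructions to extending the unit lie in $\pi_{2i-1,i}E=0$, and the spaces $\Map(S^{2i,i},E)$ are discrete. So $\Or(E)$ is a nonempty discrete space. By Proposition \ref{orient}, its points are the normed $M$-algebra structures on $E$.

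By Proposition \ref{anim}, the functor $E\mapsto E_*$ is an equivalence from even normed $M$-algebras to ordinary graded $L$-algebras. A graded $L$-algebra is the same as an object of $\FG$, so our functor is essentially surjective.

Now let $(E,x)$ and $(E',x')$ be even, and consider
\[
\Map_{\NAlg(k)}(E,E')\to\Map_{\NAlg(k)}(M,E')=\Or(E'),\qquad f\mapsto f(x).
\]
The fiber over an orientation $y$ is the space of normed $M$-algebra maps $(E,x)\to(E',y)$. By Proposition \ref{anim}, it is the set of graded ring maps $\varphi:E_*\to E'_*$ with $\varphi_*F_x=F_y$. So the mapping space is discrete, and consists of the pairs $(\varphi,y)$ satisfying this equation.

Write $y=g(x')$. The equation says precisely that $g$ is a strict isomorphism $F_{x'}\to\varphi_*F_x$. Thus $f\mapsto(\varphi,g)$, where $\varphi$ is the map induced by $f$ and $f(x)=g(x')$, is a bijection onto the morphisms of $\FG$. It respects composition.
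\end{proof}

\begin{remark}
A one-dimensional commutative formal group over any $\Z_{(p)}$-algebra, with cotangent line $\omega$, defines an object of $\FG$ with ring $\bigoplus_q\omega^{\otimes q}$. So the theorem applies to every elliptic curve over such an algebra, and to formal groups over finite fields or artinian rings. Every diagram in $\FG$, for instance a group action, lifts uniquely to a coherent diagram of normed spectra. Pullback from $\F_p$ gives $E_\infty$-realizations over every $\F_p$-scheme.
\end{remark}

\begin{corollary}\label{free}
Let $R$ be a graded $L$-algebra and $X$ a smooth $k$-scheme of finite type. Then
\[
\RR(R)^{2*,*}(X)=M^{2*,*}(X)\otimes_LR .
\]
So every $p$-local free theory over $k$ is represented by a normed spectrum.
\end{corollary}

\begin{proof}
The functor $R\mapsto\bigoplus_q\map(\Sigma^\infty X_+,\Sigma^{2q,q}\RR(R))$ preserves sifted colimits. On $\mathcal P$ it takes connective values, with $\pi_0=M^{2*,*}(X)\otimes_LR$, by Proposition \ref{poly} and (\ref{coeff}). On connective spectra $\pi_0$ preserves colimits.
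\end{proof}

Let $(L,LB)$ be the Hopf algebroid of formal group laws and strict isomorphisms. A homogeneous regular sequence $c_0,\dots,c_n$ in $L$ is \emph{invariant} if each $c_j$ has the same image under the two units $L\to LB$, modulo its predecessors. The basic example is $p,v_1,\dots,v_n$.

\begin{corollary}\label{ST}
Let $p$ be odd and let $c_0,\dots,c_n$ be an invariant regular sequence. There is a normed spectrum $V$ over $k$, built from $2^{n+1}$ $p$-local cells, with $M\wedge V\simeq M/(c_0,\dots,c_n)$.
\end{corollary}

\begin{proof}
The normed spectra $M^{\wedge(s+1)}$ are even. They form a cosimplicial object, corresponding to the nerve $R^\bullet$ of $(L,LB)$. Put $I_j=(c_0,\dots,c_{j-1})$. By invariance, $R^\bullet/I_j$ is a cosimplicial object of $\FG$. Let $E_j^\bullet$ be its realization under Theorem \ref{main}, and let $V_j=\mathop{\rm Tot}E_j^\bullet$. This is a normed spectrum by (N1).

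The spectrum $V_0$ is the $\MGL$-nilpotent completion of $\one_{(p)}$, which is its $\eta$-completion \cite{Ma}. The hyperbolic form kills $\eta$ and is a unit in $GW(k)_{(p)}=\Z_{(p)}$, as $p$ is odd. So $\eta=0$ in $\one_{(p)}$, and $V_0=\one_{(p)}$.

The spectra $\map(S^{2q,q},E_j^s)$ are discrete. Hence $(V_j)_*$ is the ring of invariants of $L/I_j$. It contains $c_j$, which vanishes in $V_{j+1}$. A nullhomotopy gives a map of cosimplicial modules $E_j^\bullet/c_j\to E_{j+1}^\bullet$. By regularity it is an isomorphism on $\pi_{**}$ in each degree, hence an equivalence. Totalizing gives $V_{j+1}\simeq V_j/c_j$. By induction $V_j$ has $2^j$ cells and $M\wedge V_j\to E^0_j=M/I_j$ is an equivalence. Take $V=V_{n+1}$.
\end{proof}

\begin{remark}
In topology, the Smith--Toda complex $V((p+1)/2)$ does not exist for $p\ge7$, even as a spectrum \cite{Na}. For $p=2$ the proof above gives normed finite cell complexes over the $\eta$-completion of $\one_{(2)}$.
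\end{remark}

\section{The Quillen idempotent and the commutativity of $\BP$}

Let $S$ be any base scheme. We recall the construction of \cite{Ve}. Cartier's theorem turns the canonical orientation of $M$ into a $p$-typical one, which defines an idempotent homotopy ring map $e:M\to M$. Its image $\BP$ comes with homotopy ring maps $u:\BP\to M$ and $\tilde e:M\to\BP$ such that $\tilde eu={\rm id}$ and $u\tilde e=e$.

On $L$, the map $e$ induces an idempotent $\varepsilon$ with image $L'=\Z_{(p)}[v_1,v_2,\dots]$. We can write $L=L'[a_i]$, where $i$ runs over the positive integers not of the form $p^j-1$ and $\varepsilon(a_i)=0$. For $n\ge1$, the motivic Morava $K$-theory is
\[
K(n)=\big(M/(p,\ a_i,\ v_j:j\ne n)\big)[v_n^{-1}].
\]
The following description of $\BP$ is standard.

\begin{lemma}\label{split}
Multiplication of $u$ by the monomials in the $a_i$ identifies $M$ with a sum of suspensions of $\BP$. The composite
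\[
j:\BP\xrightarrow{\ u\ }M\xrightarrow{\ \pi\ }M/(a_i)
\]
is an equivalence.
\end{lemma}

\begin{proof}
For compact $C$, the group $N=M^{**}(C)$ is an $(L,LB)$-comodule, and $e$ acts on it through the coaction and Cartier's isomorphism. Equivalently, $N$ is the value at the universal law of a quasi-coherent sheaf on the groupoid of formal group laws and strict isomorphisms. Cartier's isomorphism identifies the universal law with the base change along $L'\subset L$ of the universal $p$-typical law. The value of the sheaf at the latter is $eN$, so $N=L\otimes_{L'}eN$. This is the first claim. It also shows that the $a_i$ form a regular sequence on $N$ with quotient $eN$, which gives the second.
\end{proof}

\begin{theorem}\label{bp}
Let $S$ have characteristic $p$.

{\rm(i)} The homotopy ring spectrum $\BP$ has a normed structure.

{\rm(ii)} This structure is unique: every equivalence of homotopy rings $\theta:\BP\to E$, with $E$ normed, is homotopic to a normed equivalence.

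{\rm(iii)} The maps $u$ and $\tilde e$ lift to normed maps that make $\BP$ a retract of $M$ in $\NAlg(S)$. Through $u$, the spectrum $M$ is the free normed $\BP$-algebra on the $a_i$.
\end{theorem}

\begin{proof}
(i) By Corollary \ref{quot}, $Q=M/(a_i)$ is a normed $M$-algebra, with unit $\pi$. By Lemma \ref{split}, $j=\pi u$ is an equivalence of homotopy rings $\BP\to Q$. We use it to transport the normed structure.

(ii) By Proposition \ref{orient}, $\theta\tilde e$ lifts to a normed map $M\to E$. It kills the $a_i$, so by Corollary \ref{quot} it factors as $h\pi$ with $h:Q\to E$ normed. Then $hj=h\pi u=\theta\tilde eu=\theta$.

(iii) The formal group law of $Q$ is $p$-typical, since the $a_i$ generate the kernel of $\varepsilon$. Cartier's construction leaves such an orientation unchanged, so $\pi e=\pi$. In other words $j\tilde e=\pi$, and $\pi$ is a normed lift of $\tilde e$.

As in (ii), the map $e$ factors as $u'\pi$ with $u':Q\to M$ normed. We have $u'j=eu=u$, so $u'$ lifts $u$. The normed map $\pi u'$ satisfies $\pi u'j=j$. It is thus an equivalence whose underlying map is homotopic to the identity. Replacing $u'$ by $u'(\pi u')^{-1}$ gives a normed section of $\pi$. Finally, the induced normed map $\BP\{a_i\}\to M$ is an equivalence by Proposition \ref{poly} and Lemma \ref{split}.
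\end{proof}

For the converse we use \'etale realization. The next lemma is known (compare \cite{Qk}), and we recall the argument.

\begin{lemma}\label{real}
Let $K$ be an algebraically closed field of characteristic different from $p$. There is a colimit-preserving symmetric monoidal functor $\rho$ from $\SH(K)$ to $p$-complete spectra which sends $\BP$ to $BP^\wedge_p$ and $K(n)$ to the topological Morava $K$-theory.
\end{lemma}

\begin{proof}
By rigidity \cite{Ba1}, the $p$-completed \'etale localization of $\SH(K)$ is the $\infty$-category of $p$-complete spectra. This defines $\rho$. It sends $\Sigma^\infty X_+$ to the completed suspension spectrum of the \'etale homotopy type of $X$. After a choice of $p$-power roots of unity, it sends $\mathbb P^1\subset\mathbb P^\infty$ to $S^2\subset\mathbb{CP}^\infty$.

So $\rho(\MGL)$ is a connective complex oriented ring spectrum. By the Thom isomorphism and the \'etale cohomology of Grassmannians, its mod $p$ homology is polynomial on the classes $b_i$. Hence the orientation $MU^\wedge_p\to\rho(\MGL)$ is an equivalence. It matches the formal group laws, and therefore the elements of $L$. By Lemma \ref{split}, $\BP$ and $K(n)$ are obtained from $M$ by killing and inverting such elements, and $\rho$ preserves these operations.
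\end{proof}

\begin{theorem}\label{may}
For a noetherian scheme $S$ of finite Krull dimension, the following are equivalent:

{\rm(a)} $p$ is nilpotent on $S$;

{\rm(b)} $\BP\in\SH(S)$ admits a normed structure;

{\rm(c)} $\BP$ admits an $E_\infty$-ring structure;

{\rm(d)} $\BP$ admits an $E_{2p^2+4}$-ring structure;

{\rm(e)} $K(n)$ admits a normed structure for every $n\ge1$;

{\rm(f)} $K(n)$ admits an $E_2$-ring structure for some $n\ge1$.
\end{theorem}

\begin{proof}
Theorem \ref{bp} gives (a)$\Rightarrow$(b), and Corollary \ref{quot} gives (a)$\Rightarrow$(e). The implications (b)$\Rightarrow$(c)$\Rightarrow$(d) and (e)$\Rightarrow$(f) forget structure.

Suppose that (a) fails. Then $S$ has a geometric point of characteristic different from $p$. Pull back to this point, apply $\rho$, and include $p$-complete spectra into spectra. This composite is lax symmetric monoidal, so it preserves $E_m$-rings. By Lemma \ref{real}, (d) would contradict Theorem \ref{LS}. Under (f), the topological $K(n)$ would be an $E_2$-ring with $p=0$, hence an $H\F_p$-module. This is impossible, because it is nonzero and its smash product with $H\F_p$ vanishes.
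\end{proof}

\begin{remark}
The uniqueness statements concern normed structures. We make no claim that the underlying $E_\infty$-structures are the only ones. When $p$ is not nilpotent on $S$, we do not determine the largest $m$ for which $\BP$ is an $E_m$-ring. Lemma \ref{real} bounds it by the corresponding number for $BP^\wedge_p$.
\end{remark}

\end{document}
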